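\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\val}{\operatorname{value}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\PD}{\textsc{ProductDesign}}
\newcommand{\Pat}{\textsc{Pattern}}

\title{\MakeUppercase{Lower Bounds for Deepest Points and Arithmetic
Progressions, and Exact Marketing-Mix Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem of finding a point that lies in the largest number of $n$
homothets of a convex polygon is studied. For triangles it arises in the
design of a most profitable product with two qualities. An exact algorithm
with expected running time $O(n^{1.9999})$ is given, both for triangles and
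for the product design problem.

The main result is that this speedup does not extend to many directions.
Under the Strong Exponential Time Hypothesis (SETH), for every $\eps>0$ there
is a $K$ such that no $O(n^{2-\eps})$ time algorithm exists for translates of
any rational convex polygon with at least $K$ sides, or for detecting a
$K$-term arithmetic progression in a subset of $\{1,\ldots,n\}$. This restores,
under SETH, the quadratic lower bounds for classical covering and motion
planning problems that were lost when the 3SUM hypothesis was refuted. In
$\R^d$, tight $n^{d-o(1)}$ bounds are obtained for halfspace depth and for
covering a cube by slabs.
\end{abstract}

\section{Introduction}

A manufacturer entering a market has to decide what to make and what to charge
for it. Gudmundsson, Morin and Smid \cite{gms09} model a product by a price $p$
and qualities $q_1,\ldots,q_d$, whose sum is the cost of making one unit. Each
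of $n$ customers has a maximum price and a minimum value for each quality, and
buys the product if it meets all of these requirements. The $\PD(d)$ problem
asks for a product that maximizes $p-\sum_j q_j$ times the number of buyers.

They solve $\PD(1)$ in $O(n\log n)$ time. For $d=2$ they state an
$O(n^2\log n)$ bound and point to a geometric obstacle. Among products with a
fixed profit per unit, those that a customer accepts form a triangle, and these
triangles are homothetic. One therefore has to find a \emph{deepest point}, a
point that lies in as many of them as possible. They knew no subquadratic
algorithm for this and asked whether a lower bound can be proved. As evidence,
they noted that the same problem for unit disks is 3SUM-hard \cite{ah08}.

Since the work of Gajentaan and Overmars \cite{go95}, 3SUM-hardness has been
the usual explanation for quadratic running times in geometry. It no longer
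explains them, because Alman and Vassilevska Williams \cite{av26} have given a
truly subquadratic algorithm for 3SUM. Fischer \cite{f26} observed that many of
the old reductions can start instead from the detection of a $K$-term
arithmetic progression in a subset of $\{1,\ldots,N\}$. His bounds rest on a
new hypothesis of Dudek et al.\ \cite{dfg26}, that this takes $N^{2-o(1)}$ time
for fixed $K\ge4$. In higher dimensions, related halfspace problems are known
to be W[1]-hard in the dimension \cite{gkww12}; see also \cite{p26} for recent
work on placing a unit ball.

The standard hypothesis that survives is SETH \cite{ip01}: for every
$\gamma>0$ there is a $k$ such that $k$-SAT on $\nu$ variables cannot be solved
in $O(2^{(1-\gamma)\nu})$ time. We show that SETH suffices. It implies that the
exponent of detecting $K$-term progressions tends to $2$ as $K$ grows, which is
all that Fischer's reductions need. We do not know of an earlier derivation of
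this from SETH.

The proof applies to \emph{every} large enough set of rational directions, and
it extends to $\R^d$. In particular, the lower bound asked for in \cite{gms09}
holds for every rational polygon with many sides, with an exponent that tends
to $2$. For triangles we show that no quadratic lower bound holds.

Section~\ref{sec:lower} proves the general lower bound, and
Section~\ref{sec:apps} applies it to progressions, deepest points and covering.
These reductions are deterministic and produce numbers with $O(\log n)$ bits.
Section~\ref{sec:alg}, which can be read on its own, gives the subquadratic
algorithm for $\PD(2)$ and for triangles. Section~\ref{sec:conclusion} lists
what remains open. Logarithms are to base $2$, and $\Ot$ hides polylogarithmic
factors.

\section{A lower bound for many directions}
\label{sec:lower}

Fix a finite set $\Lambda\subset\Z^d\setminus\{0\}$. An instance of
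$\Pat(\Lambda)$ consists of an integer $N$ and a set
$S_\lambda\subseteq\{-N,\ldots,N\}$ for each $\lambda\in\Lambda$. The question
is whether there is a \emph{solution}, that is, a point $x\in\R^d$ with
\[
   \lambda\cdot x\in S_\lambda\qquad\text{for all }\lambda\in\Lambda\enspace .
\]
In the plane, we are given families of parallel lines and ask for a point that
lies on a line of every family. If $\Lambda$ spans $\R^d$, then trying all
values of $d$ independent forms takes $O(N^d)$ time.

Call $\Lambda$ \emph{$\Delta$-rich} if no nonzero homogeneous polynomial of
degree at most $\Delta$ vanishes on all of $\Lambda$. For $\Delta\ge1$, such a
set spans $\R^d$. In the plane, the condition says that $\Lambda$ contains more
than $\Delta$ pairwise non-parallel vectors. In any dimension,
$\{1\}\times\{0,\ldots,\Delta\}^{d-1}$ is $\Delta$-rich.

We will store a truth assignment in $x$, with $\nu/d$ variables in each
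coordinate. The difficulty is that each number $\lambda\cdot x$ may have only
about $\nu/d$ bits, while the variables of each clause must be readable from a
single one of these numbers. We first achieve this when the entries of the
vectors $\lambda$ are indeterminates.

The coordinates of $x$ are then polynomials whose exponents fill a
high-dimensional box. Multiplying by an indeterminate shifts this box by one
step, so a linear form is supported on a box that is only slightly larger. The
face that sticks out is not mixed with anything, and its coefficients can be
read off. In high dimension, almost every $k$-tuple of points of the box can be
read in this way from some form. Boxes of polynomials are a familiar source of
sets with small sums of dilates and with many similar copies of a pattern
\cite{ee94,kl06}. What we add is the use of their faces to check clauses.

Fix integers $L\ge2$ and $b,K\ge1$, and indeterminates $t_{ij}$ for
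$1\le i\le K$ and $1\le j\le d$. Let $U=\{0,\ldots,L-1\}^{K\times d}$, and
write $t^u=\prod_{i,j}t_{ij}^{u_{ij}}$ for $u\in U$. A \emph{bin} is a pair
$(j,u)$ with $1\le j\le d$ and $u\in U$, so there are $R=dL^{dK}$ bins. The bin
$(j,u)$ is \emph{exposed to $i$} if $u_{ij}=L-1$. Given an integer
$z_{j,u}\in[0,2^b)$ for each bin, put
\begin{equation}\label{eq:yz}
   z_j=\sum_{u\in U}z_{j,u}\,t^u
   \qquad\text{and}\qquad
   y_i=\sum_{j=1}^d t_{ij}\,z_j \enspace .
\end{equation}
Let $Y_i$ be the set of polynomials with integer coefficients in $[0,d2^b)$
whose degree is at most $L$ in each of $t_{i1},\ldots,t_{id}$ and at most $L-1$
in every other indeterminate. Then $y_i\in Y_i$. The number of monomials
available to a member of $Y_i$ is
\[
   M=(1+1/L)^dL^{dK}=(1+1/L)^dR/d \enspace .
\]

\begin{lem}\label{lem:exposed}
If $(j,u)$ is exposed to $i$, then $z_{j,u}$ is the coefficient of $t_{ij}t^u$
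in $y_i$. If at most $k$ bins are chosen independently and uniformly, then the
probability that there is no $i$ to which all of them are exposed is at most
$\eta=(1-L^{-k})^K$.
\end{lem}

\begin{proof}
The monomial $t_{ij}t^u$ has degree $L$ in $t_{ij}$. For $j'\ne j$, the
polynomial $t_{ij'}z_{j'}$ has degree at most $L-1$ in $t_{ij}$, so it does not
contribute to this coefficient.

For the second statement, condition on the first components of the chosen bins.
All entries of their second components are independent and uniform. Thus all
the bins are exposed to a given $i$ with probability at least $L^{-k}$, and
these events are independent for $i=1,\ldots,K$.
\end{proof}

Given a $k$-CNF formula and a placement of its variables into bins, call a
clause \emph{covered by $i$} if all its variables lie in bins exposed to $i$.
Call it \emph{uncovered} if there is no such $i$.

\begin{lem}\label{lem:place}
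For a $k$-CNF formula with $\nu$ variables and at most $c\nu$ clauses, one can
find in polynomial time a placement with at most $2\eta c\nu$ uncovered clauses
and at most $\nu/R+\sqrt{2\nu}$ variables in each bin.
\end{lem}

\begin{proof}
Place the variables independently and uniformly. Let $X$ be the number of
uncovered clauses, and let $n_B$ be the number of variables in bin $B$. By
Lemma~\ref{lem:exposed} and the formula for the variance of a binomial
variable,
\[
   \frac{X}{\eta c\nu}+\frac1\nu\sum_B(n_B-\nu/R)^2
\]
has expectation at most $2$. Since $k$ and $R$ are constants, its conditional
expectation given the places of some of the variables can be computed in
polynomial time. Placing the variables one at a time, without ever increasing
this expectation, gives the required placement.
\end{proof}

Next we replace the indeterminates by integers. Call
$\lambda_1,\ldots,\lambda_K\in\Z^d$ \emph{$C$-generic} if the substitution
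$t_{ij}=\lambda_{ij}$ gives a nonzero value to every nonzero integer polynomial
whose coefficients have absolute value at most $C$ and whose degree in each
indeterminate is at most $C$.

\begin{lem}\label{lem:generic}
For all $d$, $K$ and $C$ there is a $\Delta\ge1$ such that, for every
$\Delta$-rich $\Lambda\subset\Z^d$, there are $C$-generic vectors
$\lambda_1,\ldots,\lambda_K$, each a positive integer multiple of a member of
$\Lambda$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the finite set of polynomials in the definition, and let
$\Delta=dC|\mathcal F|$. We choose $\lambda_1,\lambda_2,\ldots$ in turn, so
that every $f\in\mathcal F$ remains a nonzero polynomial in the indeterminates
that have not yet been replaced.

At step $i$, view each partially evaluated $f$ as a polynomial in the $t_{i'j}$
with $i'>i$, and select one of its nonzero coefficients. This coefficient is a
polynomial in $t_{i1},\ldots,t_{id}$ of total degree at most $dC$. The product
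$G$ of the selected coefficients is nonzero and has degree at most $\Delta$.
Its homogeneous part of highest degree is therefore nonzero at some
$\lambda\in\Lambda$. Hence $G(\mu\lambda)$ is a nonzero polynomial in $\mu$,
and $G(\mu\lambda)\neq0$ for some positive integer $\mu$. Take
$\lambda_i=\mu\lambda$.
\end{proof}

Evaluation at generic vectors loses no information, but it produces numbers
that are far too large. We compress several evaluations at once modulo a prime,
in the spirit of Ruzsa's modelling lemma \cite{r92}. A \emph{word} is an
$m$-tuple of integer polynomials. Words are added, and multiplied by
polynomials, componentwise.

\begin{lem}\label{lem:hash}
Let $\lambda_1,\ldots,\lambda_K$ be $C$-generic for $C=\max\{L,d2^b\}$. For
every sufficiently large $m$ there are a prime $q\le 2K(2d2^b)^{Mm}$ and a map
$h$ from words to $\{0,\ldots,q-1\}$ that is injective on each $Y_i^m$ and
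satisfies, for all $i$ and all words $f_1,\ldots,f_d$,
\begin{equation}\label{eq:linear}
   h\Bigl(\sum_j t_{ij}f_j\Bigr)\equiv\sum_j\lambda_{ij}\,h(f_j)\pmod q
   \enspace .
\end{equation}
\end{lem}

\begin{proof}
Write $f(\lambda)$ for the value of $f$ at $t_{ij}=\lambda_{ij}$. Let
$W=K(2d2^b)^{Mm}$, and choose a prime $q$ with $W<q\le2W$. If $f$ is a nonzero
difference of two members of some $Y_i$, then $f(\lambda)\ne0$ by genericity.
There are finitely many such $f$, and they do not depend on $m$. So, for large
$m$, none of the values $f(\lambda)$ is divisible by $q$.

Choose $\beta_1,\ldots,\beta_m$ independently and uniformly modulo $q$, and
define
\[
   h(f^1,\ldots,f^m)=\sum_{s=1}^m\beta_s f^s(\lambda)\bmod q \enspace .
\]
This map is additive modulo $q$ and satisfies (\ref{eq:linear}). A nonzero
difference of two members of $Y_i^m$ is mapped to $0$ with probability $1/q$.
Over all $i$ there are at most $W<q$ such differences, so some choice of the
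$\beta_s$ maps none of them to $0$.
\end{proof}

The last ingredient is the Sparsification Lemma \cite{ipz01}. It states that,
for every $k$ and $\gamma>0$, there is a $c$ such that a $k$-CNF formula on
$\nu$ variables can be written, in $2^{\gamma\nu}\nu^{O(1)}$ time, as a
disjunction of at most $2^{\gamma\nu}$ $k$-CNF formulas on the same variables,
each with at most $c\nu$ clauses.

\begin{thm}\label{thm:main}
Assume SETH. For every $d\ge2$ and $\eps>0$ there is a $\Delta$ such that, for
every $\Delta$-rich set $\Lambda\subset\Z^d\setminus\{0\}$, there is no
$O(N^{d-\eps})$ time algorithm for $\Pat(\Lambda)$.
\end{thm}

\begin{proof}
We may assume that $\eps\le1$. Choose the constants in the following order.
\begin{enumerate}
\item Choose $\gamma>0$ with $2\gamma+(1+\gamma)^4(1-\eps/d)<1-\gamma$.
\item Choose $k$ so that $k$-SAT has no $O(2^{(1-\gamma)\nu})$ time algorithm,
      and take $c$ from the Sparsification Lemma.
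\item Choose $L$ and $b$ with $(1+1/L)^d\le1+\gamma$ and $\log(2d)\le\gamma b$.
\item Choose $K$ so that $2kc\eta\le\gamma$, where $\eta=(1-L^{-k})^K$.
\item Take $\Delta$ from Lemma~\ref{lem:generic} with $C=\max\{L,d2^b\}$.
\end{enumerate}
Suppose that $\Lambda$ is $\Delta$-rich and that $\Pat(\Lambda)$ can be solved
in $O(N^{d-\eps})$ time.

Let $A$ be a matrix whose rows are $d$ independent members of $\Lambda$, and
let $D=|\det A|$. The substitution $x=DA^{-1}x'$ keeps all the forms integral,
preserves richness, and does not change the answer to any instance. We may
therefore assume that $\Lambda$ contains $De_1,\ldots,De_d$, where the $e_j$
are the unit coordinate vectors.

Let $\lambda_i=\mu_i\lambda_i'$, with $\lambda_i'\in\Lambda$, be the vectors
given by Lemma~\ref{lem:generic}. Let $H$ be the largest $\ell_1$-norm of a
$\lambda_i$ or of a member of $\Lambda$. Take $m$, $q$ and $h$ from
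Lemma~\ref{lem:hash} and put $Q=2Hq+1$. Since $H$ and $K$ do not depend on $m$,
we can take $m$ so large that
\begin{equation}\label{eq:Q}
   \log Q\le(1+\gamma)Mm\,(b+\log(2d))\le(1+\gamma)^3\,Rbm/d \enspace .
\end{equation}
All the objects chosen so far have constant size.

Now consider a $k$-CNF formula on $\nu$ variables. Sparsify it, and apply
Lemma~\ref{lem:place} to each resulting formula. At most
$2k\eta c\nu\le\gamma\nu$ variables occur in uncovered clauses. Try every
assignment to these variables that satisfies the uncovered clauses, and
substitute it into the formula. We obtain at most $2^{2\gamma\nu}$ formulas,
each with a placement in which all clauses are covered. The original formula is
satisfiable if and only if one of them is. We turn each such formula $\phi$
into one instance of $\Pat(\Lambda)$.

Let $r=\lceil(\nu/R+\sqrt{2\nu})/(bm)\rceil$. Give each bin $rm$ integers of
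$b$ bits, and give each variable its own bit in its bin. Any setting of all the
bits defines an assignment. Through (\ref{eq:yz}), it also defines words
$z_j^{(\rho)}$ and $y_i^{(\rho)}=\sum_jt_{ij}z_j^{(\rho)}\in Y_i^m$ for
$0\le\rho<r$. We encode the setting by the point $x$ with
\begin{equation}\label{eq:code}
   x_j=\sum_{\rho=0}^{r-1}h\bigl(z_j^{(\rho)}\bigr)\,Q^\rho \enspace .
\end{equation}
An integer that can occur as the right side of (\ref{eq:code}) is called a
\emph{code}. Different coordinates use different bins, so every $d$-tuple of
codes encodes some setting. With $N=HQ^r$, every such tuple has
$|\lambda\cdot x|\le N$ for all $\lambda\in\Lambda$.

If $x$ encodes a setting, then
\[
   \lambda_i\cdot x=\sum_{\rho=0}^{r-1}a_\rho Q^\rho,
   \qquad\text{where}\quad
   a_\rho=\sum_j\lambda_{ij}\,h\bigl(z_j^{(\rho)}\bigr) \enspace .
\]
Since $|a_\rho|\le Hq<Q/2$, the $a_\rho$ are the balanced base-$Q$ digits of
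$\lambda_i\cdot x$. By (\ref{eq:linear}), $a_\rho\equiv h(y_i^{(\rho)})\pmod q$,
and this determines $y_i^{(\rho)}$ because $h$ is injective on $Y_i^m$. By
Lemma~\ref{lem:exposed}, these words determine all the bits in the bins exposed
to $i$. Say that an integer \emph{passes test $i$} if this decoding procedure
succeeds on it, and the decoded bits satisfy every clause of $\phi$ that is
covered by $i$.

For $\lambda\in\Lambda$, let $S_\lambda$ consist of the integers
$s\in[-N,N]$ such that
\begin{enumerate}
\item[(a)] if $\lambda=De_j$ for some $j$, then $s/D$ is a code; and
\item[(b)] for every $i$ with $\lambda_i'=\lambda$, the integer $\mu_is$ passes
           test $i$.
\end{enumerate}
These sets can be built in $N\nu^{O(1)}$ time. The encoding of a satisfying
assignment is a solution. Conversely, by (a), any solution encodes some setting
of the bits. By (b), the corresponding assignment satisfies every clause that
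is covered by some $i$, and these are all the clauses of $\phi$.

Finally, $r=(1+o(1))\nu/(Rbm)$, so (\ref{eq:Q}) gives
$\log N\le(1+\gamma)^4\nu/d$ for large $\nu$. The original formula is therefore
decided in time
\[
   2^{2\gamma\nu}N^{d-\eps}\nu^{O(1)}
   \le 2^{(2\gamma+(1+\gamma)^4(1-\eps/d))\nu}\,\nu^{O(1)}
   =O\bigl(2^{(1-\gamma)\nu}\bigr) \enspace ,
\]
contrary to the choice of $k$.
\end{proof}

\section{Progressions, deepest points and covering}
\label{sec:apps}

Let $\Lambda_K=\{(1,i):0\le i<K\}$, which is $(K-1)$-rich. The problem
$\Pat(\Lambda_K)$ asks for an arithmetic progression $s_0,\ldots,s_{K-1}$,
possibly constant, with $s_i$ in a given set $S_i$. Behrend's construction
\cite{b46} reduces this to the version with a single set.

\begin{thm}\label{thm:ap}
Assume SETH. For every $\eps>0$ and every sufficiently large constant $K$, no
$O(N^{2-\eps})$ time algorithm decides whether a subset of $\{1,\ldots,N\}$
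contains a nonconstant $K$-term arithmetic progression.
\end{thm}

\begin{proof}
Take $K\ge3$ so large that Theorem~\ref{thm:main} applies to $\Lambda_K$ with
$\eps/2$ in place of $\eps$. Given an instance of $\Pat(\Lambda_K)$, add $N$ to
all its numbers, so that they lie in $[0,2N]$.

Write these numbers in base $B=2^{\lceil\sqrt{\log N}\rceil}$. The colour of a
number consists of the set of positions at which its digit is at least $B/2$,
together with the sum of the squares of its digits. There are $N^{o(1)}$
colours. Suppose that $a$, $a'$, $a''$ have the same colour and $a+a''=2a'$. At
each position, the corresponding combination of digits has absolute value less
than $B$, so it is zero. The digit vector of $a'$ is thus the midpoint of the
other two. All three have the same length, so $a=a'=a''$.

For each of the $N^{o(1)}$ ways of choosing one colour class $S_i'$ from each
$S_i$, form the set $A=\bigcup_i(S_i'+5Ni+1)$. A progression with
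$s_i\in S_i'$ gives an increasing progression in $A$. Conversely, let
$s_\tau+5Ni_\tau+1$, for $0\le\tau<K$, be an increasing progression in $A$,
where $s_\tau\in S'_{i_\tau}$. The second differences of the $s_\tau$ have
absolute value at most $4N$, so both $(s_\tau)$ and $(i_\tau)$ are
progressions. The second one is not constant, since a colour class contains no
nonconstant $3$-term progression. Hence $i_\tau=\tau$, and $(s_\tau)$ is a
solution. An $O(N^{2-\eps})$ time algorithm for single sets would thus solve
$\Pat(\Lambda_K)$ in $N^{2-\eps+o(1)}$ time, a contradiction.
\end{proof}

We turn to deepest points. The \emph{depth} of a point with respect to a family
of sets, in which repetitions are allowed, is the number of members that
contain it. A facet of a polytope supplies halfspaces of only one orientation,
so the number of these halfspaces containing $x$ is a monotone function of
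$\lambda\cdot x$. As in reductions for $(\min,+)$-convolution \cite{cmww19}, we
obtain monotonicity by adding linear terms that cancel in the sum.

\begin{thm}\label{thm:depth}
Assume SETH, let $d\ge2$ and $\eps>0$, and let $\Delta$ be as in
Theorem~\ref{thm:main}. No $O(n^{d-\eps})$ time algorithm computes the maximum
depth of
\begin{enumerate}
\item $n$ closed halfspaces in $\R^d$; or
\item $n$ translates of $P$, where $P$ is any fixed $d$-dimensional convex
      polytope with rational vertices whose facet normals form a $\Delta$-rich
      set.
\end{enumerate}
For $d=2$, the second statement applies to every rational convex polygon with
more than $2\Delta$ sides.
\end{thm}

\begin{proof}
For the first statement, take any $\Delta$-rich $\Lambda$ with
$\Lambda=-\Lambda$. For the second, let $\Lambda$ consist of the primitive
integer outer normals of $P$. In both cases there are positive integers
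$w_\lambda$ with $\sum_\lambda w_\lambda\lambda=0$. For $P$, this holds because
the unit normals weighted by the facet volumes sum to zero, and a rational
linear system with a positive real solution has a positive integer solution.

Consider an instance of $\Pat(\Lambda)$, and let $\chi_\lambda$ be the
indicator function of $S_\lambda$. For each $\lambda$ and each integer
$a\in[-N,N]$, take
\[
   w_\lambda+\chi_\lambda(a)-\chi_\lambda(a+1)\ge0
\]
copies of the halfspace $\{\lambda\cdot x\le a\}$. Let $W=O(N)$ be the total
number of these halfspaces. For a point $x$, put
$s_\lambda=\lceil\lambda\cdot x\rceil$. If $s_\lambda\le N$, then the number of
halfspaces with normal $\lambda$ that contain $x$ is at most
\[
   w_\lambda(N+1-s_\lambda)+\chi_\lambda(s_\lambda) \enspace ,
\]
and equality holds when $s_\lambda\ge-N$, since the sum telescopes.

Now add $W$ more copies of $\{\lambda\cdot x\le N\}$ for every $\lambda$, and
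set
\[
   T=|\Lambda|W+(N+1)\sum_\lambda w_\lambda+|\Lambda| \enspace .
\]
A point with $s_\lambda>N$ for some $\lambda$ has depth at most
$|\Lambda|W<T$. Any other point has depth at most
\[
   T-\sum_\lambda w_\lambda s_\lambda
    -\sum_\lambda\bigl(1-\chi_\lambda(s_\lambda)\bigr) \enspace .
\]
We have $\sum_\lambda w_\lambda s_\lambda\ge
\sum_\lambda w_\lambda\,\lambda\cdot x=0$, with equality only if
$s_\lambda=\lambda\cdot x$ for all $\lambda$. Therefore the solutions have
depth $T$ and all other points have smaller depth. There are $O(N)$ halfspaces,
so the first statement follows.

For the second, fix a rational point $o_\lambda$ in the relative interior of
the facet with normal $\lambda$. Replace each halfspace
$\{\lambda\cdot x\le a\}$ by
\[
   \rho\,(P-o_\lambda)+a\lambda/\|\lambda\|^2 \enspace .
\]
This polytope is contained in the halfspace. All solutions lie in a ball of
radius $O(N)$ about the origin, and for a suitable integer $\rho=O(N)$ the
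polytope and the halfspace agree inside this ball. Hence the maximum depth is
still $T$ if and only if there is a solution. Scaling by $1/\rho$ gives
translates of $P$. Finally, a convex polygon with more than $2\Delta$ sides has
more than $\Delta$ pairwise non-parallel normals.
\end{proof}

A \emph{slab} is the closed region between two parallel hyperplanes.

\begin{thm}\label{thm:cover}
Assume SETH, and let $d\ge2$ and $\eps>0$. No $O(n^{d-\eps})$ time algorithm
decides whether $n$ slabs cover a given cube in $\R^d$, or computes the volume
of the union of $n$ simplices in $\R^d$.
\end{thm}

\begin{proof}
Take $\Lambda$ to which Theorem~\ref{thm:main} applies. The subspace
$\{(\lambda\cdot x)_{\lambda\in\Lambda}:x\in\R^d\}$ is the kernel of a fixed
integer matrix $G$. Choose a rational $\theta\in(0,1/2)$ such that all entries
of $Gv$ have absolute value less than $1$ whenever $\|v\|_\infty\le\theta$. If
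an integer vector $s$ is within $\ell_\infty$-distance $\theta$ of the
subspace, then $Gs=0$, so $s$ lies in the subspace.

Given an instance, choose a cube of side $O(N)$ that contains all solutions.
For each $\lambda$, the points of the cube at which $\lambda\cdot x$ has
distance at least $\theta$ from $S_\lambda$ are exactly those covered by a set
of $O(N)$ slabs. No solution is covered by any of these slabs. Conversely, an
uncovered point gives integers $s_\lambda\in S_\lambda$ with
$|\lambda\cdot x-s_\lambda|<\theta$, and then there is a solution by the choice
of $\theta$.

The part of a slab inside the cube is a union of $O(1)$ simplices. The
uncovered set is relatively open in the cube, so it is nonempty if and only if
it has positive volume. This gives the second statement.
\end{proof}

\paragraph{Remark.}
Halfspace depth and covering by slabs can be solved in $O(n^d)$ time by
constructing an arrangement of hyperplanes \cite{eos86}, so the exponent $d$ is
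tight for both.

\paragraph{Remark.}
Drawing the set $S_i$ on the horizontal line at height $i$ turns an instance of
$\Pat(\Lambda_K)$ into an instance of what Fischer \cite{f26} calls
$K$-GeomBase: is there a non-horizontal line through $K$ of the points? By
Theorem~\ref{thm:main}, any problem to which $K$-GeomBase reduces in $\Ot(n)$
time, for every constant $K$, requires $n^{2-o(1)}$ time under SETH. Fischer
gives such a reduction in full for moving a rod among $n$ segments in the
plane. He also notes that the published reductions for eighteen other problems
adapt in the same way. These include separating segments by a line, visibility
between two segments, and detecting a hole in a union of triangles.

\section{A subquadratic exact algorithm for bidimensional products}
\label{sec:alg}

In this section we work in the real RAM. The \emph{$(\min,+)$-convolution} of
real sequences $(a_i)$ and $(b_i)$ is the sequence $(\min_i(a_i+b_{t-i}))_t$.
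Suppose that, for length $m$, it can be computed in $O(m^{2-\delta})$ expected
time, where $0<\delta\le1/2$. We may take $\delta=0.001$. Indeed, the
$(\min,+)$-product of real $m\times m$ matrices has a Las Vegas algorithm with
expected time $O(m^{2.998})$ \cite{av26}, and a convolution reduces to
$O(\sqrt m)$ such products of order $O(\sqrt m)$ \cite{bcd14}.

Profit depends on three free parameters, so the task is to save more than a
factor of $n$ over exhaustive search. We show that, in most parts of the search
space, few values of each parameter are worth trying. The remaining parts are
handled by convolutions.

Let $S\subset\{1,\ldots,n\}^3$ be a set of $n$ points, no two of which agree in
any coordinate. Let $F(x)$ be the number of $s\in S$ with $s\le x$
coordinatewise. Given real tables $c_1,c_2,c_3$, and a concave function $\psi$
on the nonnegative integers that can be evaluated in constant time, define
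\[
   \val(x)=\psi(F(x))-c_1(x_1)-c_2(x_2)-c_3(x_3),
   \qquad x\in\{1,\ldots,n\}^3 \enspace .
\]
A range tree evaluates $F$ in $\Ot(1)$ time. Put
$Z=\lceil n^{\delta/(6+5\delta)}\rceil$ and $g=\lceil(nZ)^{1/3}\rceil$, so that
\begin{equation}\label{eq:params}
   g^3=\Theta(nZ),\qquad g^\delta=\Theta(Z^{2+2\delta}),\qquad g=\Omega(Z^6)
   \enspace .
\end{equation}
Divide each axis into $r=\lceil n/g\rceil$ \emph{blocks} of at most $g$
consecutive positions. A \emph{cell} is a product of three blocks. Our first
goal is to compute the maximum value in every cell.

A \emph{list} is a sequence of options $y$ with nondecreasing counts $t(y)$ and
arbitrary costs $c(y)$. Its \emph{best response} to $u$ is the first option
that maximizes $\psi(u+t(y))-c(y)$.

\begin{lem}\label{lem:monotone}
The best response is nonincreasing in $u$. The best responses of a list with
$m$ options to $m'$ given values can be found in $\Ot(m+m')$ time.
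\end{lem}

\begin{proof}
For $y<y'$, concavity makes $\psi(u+t(y'))-\psi(u+t(y))$ nonincreasing in $u$.
So once $y$ is at least as good as $y'$, it remains so. For the algorithm, find
the response to the median value by a scan, split the list at that response,
and recurse on both sides.
\end{proof}

Fix a block $I$ on some axis, let $w$ denote the other two coordinates, and
write $F(w,y)$ and $\val(w,y)$ for $y\in I$. Let $A(w)$ be the set of positions
in $I$ of those points of $S$ whose other two coordinates are at most $w$. Then
\begin{equation}\label{eq:state}
   F(w,y)=F(w,\min I-1)+|A(w)\cap[1,y]| \enspace .
\end{equation}
Build a balanced binary tree on $I$, and identify each node with its interval.
Trees of this kind are used for planar problems in \cite{dem96,nps12}. An
internal node $v$ \emph{points}, at $w$, to the child that contains the first
maximizer of $\val(w,\cdot)$ on $v$. Following the pointers from the root leads
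to the first maximizer on $I$.

For $w\le w'$, call $v$ \emph{unsettled} on $[w,w']$ if
$A(w)\cap v\ne A(w')\cap v$, or if $v$ points to different children at $w$ and
at $w'$. Otherwise $v$ is \emph{settled}. For a cell $Q=I_1\times I_2\times
I_3$, let $k_j(Q)$ be the number of nodes in the tree on $I_j$ that are
unsettled on the product of the other two blocks.

\begin{lem}\label{lem:unsettled}
A node that is settled on $[w,w']$ points to the same child throughout
$[w,w']$. Moreover, $\sum_Qk_j(Q)=\Ot(n^2/g)$ for each $j$.
\end{lem}

\begin{proof}
As $w$ increases, the set $A(w)\cap v$ only grows. While this set stays the
same, the positions of $v$ form a fixed list that responds to the nondecreasing
quantity $F(w,\min v-1)$. By Lemma~\ref{lem:monotone}, the pointer of $v$ can
then move only from right to left. This proves the first statement.

Along an increasing sequence of values of $w$, the set $A(w)\cap v$ changes at
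most $|v|$ times, and the pointer changes at most once in each stretch on which
the set is constant. The $r^2$ cells that use the block $I$ fall into $2r-1$
diagonals. Along a diagonal, the upper corner of each rectangle $[w,w']$ is
below the lower corner of the next. So $v$ is unsettled for at most $2|v|+1$
cells of a diagonal. Summing over the nodes, the diagonals and the $r$ blocks
gives $O(r^2g\log g)=\Ot(n^2/g)$.
\end{proof}

\begin{lem}\label{lem:candidates}
After $\Ot(ng^2)$ preprocessing time, the first maximizer of $\val(w,\cdot)$ on
any block can be found in $\Ot(1)$ time. For any cell $Q$ and axis $j$, one can
find in $\Ot(1+k_j(Q))$ time a set $C_j$ of at most $1+k_j(Q)$ positions that
contains the $j$th coordinate of the lexicographically first maximizer in $Q$.
\end{lem}

\begin{proof}
The set $A(w)$ is determined by the ranks of the two coordinates of $w$ among
the at most $g$ points of the block, so it has $O(g^2)$ possible values. For
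each value $A$ and each node $v$, store $|A\cap v|$. Also store the least
$u\in\{0,\ldots,n\}$, if any, for which $v$ points left when position $y$ has
count $u+|A\cap[1,y]|$. By Lemma~\ref{lem:monotone}, these thresholds can be
computed from the leaves upward by binary search, in $\Ot(1)$ time per node.
The total time is $\Ot(rg^3)=\Ot(ng^2)$. By (\ref{eq:state}), any pointer can
now be evaluated, and any node tested for being settled, in $\Ot(1)$ time.

To find $C_j$, search from the root. Follow the pointer at a settled node and
enter both children at an unsettled one. At most $1+k_j(Q)$ leaves are reached.
By Lemma~\ref{lem:unsettled}, they include the first maximizer on $I_j$ for
every choice of the other two coordinates in $Q$. The $j$th coordinate of the
lexicographically first maximizer in $Q$ is one of these.
\end{proof}

\begin{lem}\label{lem:cells}
The maximum value in every cell can be computed in $\Ot(n^2/Z)$ expected time
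in total.
\end{lem}

\begin{proof}
By (\ref{eq:params}), the preprocessing time $\Ot(ng^2)$ is within this bound,
and so is the number of cells. A \emph{column} is the product of two blocks and
the whole remaining axis. It is \emph{heavy} if it contains more than $Z^2$
points of $S$, so there are at most $3n/Z^2$ heavy columns. We distinguish
three kinds of cells.

\emph{Cells in a heavy column.} Suppose that the column is
$I_1\times I_2\times\{1,\ldots,n\}$, and let $o=(\min I_1,\min I_2)$. Sweep $z$
from $1$ to $n$. The function $F(x_1,x_2,z)-F(o,z)$ on $I_1\times I_2$ takes
values in $\{0,\ldots,2g\}$. It changes only when $z$ reaches one of the at
most $2g$ points with $s_1\in I_1$ or $s_2\in I_2$. After each change, update
this function and find the least cost $c_1(x_1)+c_2(x_2)$ for each of its
values, in $O(g^2)$ time. This gives a list, and the optimum at height $z$ is
given by its best response to $F(o,z)$. By Lemma~\ref{lem:monotone}, all cells
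of the column are solved in $\Ot(g^3+n)=\Ot(nZ)$ time. Over all heavy columns
this is $\Ot(n^2/Z)$.

For every other cell $Q$, compute $C_1$ and $C_2$ with
Lemma~\ref{lem:candidates}.

\emph{Cells with $|C_1|\le g/Z$.} For each pair in $C_1\times C_2$, find the
best third coordinate in $\Ot(1)$ time. Since
\[
   |C_1||C_2|\le 1+k_1(Q)+(g/Z)\,k_2(Q) \enspace ,
\]
Lemma~\ref{lem:unsettled} bounds the total time by $\Ot(r^3+n^2/Z)$.

\emph{Cells with $|C_1|>g/Z$.} By Lemma~\ref{lem:unsettled}, there are
$\Ot(n^2Z/g^2)$ of these. The three columns through such a cell contain at most
$3Z^2$ points of $S$. Following Overmars and Yap \cite{oy91}, we cut $I_1$ and
$I_2$ just before the corresponding coordinates of these points. We add further
cuts so that each of the two blocks has $O(Z^2)$ pieces, all of length
$O(g/Z^2)$.

Consider a box $J_1\times J_2\times I_3$, where $J_1$ and $J_2$ are pieces. For
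each $s\in S$, at most one of the conditions $s_j\le x_j$ is nonconstant on
this box. Indeed, if two were, then $s$ would lie in a column through the cell,
and our cuts would have made one of the two constant. Therefore, on the box,
\[
   F(x)=t_0+t_1(x_1)+t_2(x_2)+t_3(x_3) \enspace ,
\]
where each $t_j$ with $j\ge1$ starts at $0$ and grows in steps of at most $1$.
These functions can be tabulated in $\Ot(g)$ time. For $j=1,2$, record the
least cost for each value of $t_j$. One $(\min,+)$-convolution of length
$O(g/Z^2)$, with large numbers as padding, then gives the least cost for each
value of $t_1+t_2$. Lemma~\ref{lem:monotone} finds the best $x_3$ for all these
values in $\Ot(g)$ time. By (\ref{eq:params}), the whole cell takes
\[
   \Ot\bigl(Z^4((g/Z^2)^{2-\delta}+g)\bigr)
   =\Ot\bigl(Z^{2\delta}g^{2-\delta}+Z^4g\bigr)=\Ot(g^2/Z^2)
\]
expected time. Over all cells of this kind, that is $\Ot(n^2/Z)$.
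\end{proof}

\begin{thm}\label{thm:alg}
There are Las Vegas algorithms with expected running time
$\Ot(n^{2-\delta/(6+5\delta)})$ for $\PD(2)$ and for finding a deepest point
among $n$ homothetic triangles. In particular, both problems can be solved
exactly in $O(n^{1.9999})$ expected time.
\end{thm}

\begin{proof}
Map each customer and each product $(p,q_1,q_2)$ to $(-p,q_1,q_2)$. A customer
buys a product exactly when the product's point dominates the customer's point.
The profit per unit is minus the sum of the coordinates.

Let $S$ be obtained by replacing the customers' coordinates by their ranks,
with ties broken arbitrarily, and let $c_j(y)$ be the coordinate of rank $y$ on
axis $j$. Put $c(x)=\sum_jc_j(x_j)$. The product
$(c_1(x_1),c_2(x_2),c_3(x_3))$ has at least $F(x)$ buyers. Any product with a
buyer can be lowered to one of this form, with $F(x)$ equal to its original
number of buyers. Hence the optimal profit is the larger of $0$ and
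$\max_x(-c(x)F(x))$.

For $V\ge0$, let $\psi(t)=-V/t$ for $t\ge1$, and let $\psi(0)=-B$, where $B$
exceeds $2V$ and every $|c(x)|$. This function is concave, and $\val(x)>0$ if
and only if $-c(x)F(x)>V$. So Lemma~\ref{lem:cells} identifies all cells whose
best profit exceeds $V$.

We use this in the usual randomized way \cite{c99}. Start with $V=0$. While
there are such cells, choose one uniformly, search it exhaustively in
$\Ot(g^3)$ time, and raise $V$ to its best profit. With probability at least
$1/2$, a round removes at least half of the remaining cells. The expected
number of rounds is therefore $O(\log n)$.

After an affine map, a family of homothetic triangles consists of sets
$\{y\in\R^3:y\ge s,\ y_1+y_2+y_3=0\}$. Pass to the ranks of the points $s$ as
before. Some point has depth at least $k$ if and only if some $x$ has
$F(x)\ge k$ and $c(x)\le0$, since a coordinate can then be raised to reach the
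plane. For the concave function $\psi(t)=B\min\{0,t-k\}$, where $B$ exceeds
every $|c(x)|$, this says that $\val(x)\ge0$. A binary search on $k$, followed
by an exhaustive search of one cell, finds a deepest point.
\end{proof}

\paragraph{Remark.}
The markets in \cite{gms09} are required to be Pareto optimal, meaning that no
customer has both a strictly lower price and strictly higher requirements in
all qualities than another. Theorem~\ref{thm:alg} does not need this.

\medskip

Our last result is a partial converse. A near-linear algorithm for $\PD(2)$
would give one for computing a single entry of a threefold
$(\min,+)$-convolution, for which none is known.

\begin{thm}\label{thm:converse}
Given three integer sequences $a^1,a^2,a^3$ indexed by $1,\ldots,m$, with
$m\ge3$, the number
$\mu=\min\{a^1_{i_1}+a^2_{i_2}+a^3_{i_3}:i_1+i_2+i_3=m\}$ can be computed in
$O(m)$ time plus the time to solve one Pareto optimal instance of $\PD(2)$ with
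$3m$ customers.
\end{thm}

\begin{proof}
Let $W$ bound the absolute values of the entries, and put $B=5W+1$ and
$\theta=1/(40mB)$. Setting $a^j_0=B$ and allowing the index $0$ does not change
$\mu$. The numbers $X_j(i)=i+\theta(a^j_i-B)$ increase with $i$, and
$X_j(0)=0$. In the coordinates $(2m-p,q_1,q_2)$, place a customer at
$X_j(i)e_j$ for $1\le j\le3$ and $1\le i\le m$. Any two customers agree in some
coordinate, so the market is Pareto optimal.

An optimal product has the form $(X_1(i_1),X_2(i_2),X_3(i_3))$. Such a product
has $s=i_1+i_2+i_3$ buyers, and its profit is
\[
   m^2-(s-m)^2+\theta s\,\bigl(3B-a^1_{i_1}-a^2_{i_2}-a^3_{i_3}\bigr)
   \enspace .
\]
The last term lies in $[0,1/2)$. So the optimum has $s=m$ and equals
$m^2+\theta m(3B-\mu)$.
\end{proof}

\section{Conclusions}
\label{sec:conclusion}

The complexity of finding a deepest point among homothets of a polygon depends
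on its number of sides. For triangles the problem is truly subquadratic, and so
is $\PD(2)$. Under SETH, the exponent tends to $2$ as the number of sides
grows, whatever the rational shape of the polygon. The same reduction gives
SETH-based lower bounds for long arithmetic progressions and for the geometric
problems to which they reduce.

Our lower bounds approach the exponent $2$ only in the limit. They do not prove
the hypothesis of Dudek et al.\ for any fixed $K$, and they say nothing about
$K=4$. Can $4$-term progressions be detected in truly subquadratic time? Can a
deepest point among translates of a quadrilateral be found that fast?

Theorems~\ref{thm:alg} and~\ref{thm:converse} tie $\PD(2)$ to
$(\min,+)$-convolution, but the first loses a constant factor in the saving
$\delta$. Can this loss be avoided? The other question raised in \cite{gms09},
on introducing several products at once, is not addressed here.

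\end{document}
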